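\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}

\begin{document}

\title{Profinite invariance of the volume\\ of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The profinite completion of a finitely generated group records its finite
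quotients. Reid \cite{Re} asked whether it distinguishes the lattices of a
rank one Lie group from each other. The first test is whether it determines
the covolume, as it does for irreducible lattices of higher rank with the
congruence subgroup property \cite{KKK}. For hyperbolic $3$-manifolds Liu
showed that it leaves only finitely many possibilities \cite{L1}, and he
derived the invariance of the volume from a conjecture on $p$-adic
regulators \cite{L2}. Hanany \cite{Ha} proved the regularity of profinite
isomorphisms in this dimension, and Xu \cite{Xu} obtained rigidity among the
lattices of $PSL_2(\C)$; see also \cite{Ho}. This line of work rests on
surface bundles. In even dimensions one can use the Euler characteristic.
In odd dimensions $n\ge5$ neither tool is available, and to our knowledge
the question about the volume has been open, even for arithmetic manifolds.

We answer it for closed hyperbolic manifolds with virtually special
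fundamental group. Two ideas are taken from Liu: to match conjugacy classes
by twisted Lefschetz numbers, and to compare fundamental classes by
regulators. A new difficulty appears for $n\ge5$. The holonomy of one
manifold gives a representation of the other fundamental group in
$SO_{n+1}(\C)$, and congruence quotients do not tell in which real form it
lies. Most of the proof serves to show that this form is $SO(n,1)$. We do not
prove that the two manifolds are isometric, and we make no claim about
lattices which are not cocompact or not virtually special.

\begin{definition}
A group is \emph{virtually special} if it has a subgroup of finite index
which is the fundamental group of a compact special cube complex \cite{HW1}.
\end{definition}

Among the cocompact lattices of hyperbolic space, this holds for the
arithmetic ones of simplest type \cite{BHW}, which exist in every dimension,
and for reflection groups \cite{HW2}. We use three properties of a virtually
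special cocompact lattice $\Gamma$ and of its subgroups of finite index.
It is \emph{good}: $H^*(\widehat\Gamma;A)\to H^*(\Gamma;A)$ is bijective for
every finite module $A$. It is \emph{conjugacy separable}: elements which are
conjugate in $\widehat\Gamma$ are conjugate in $\Gamma$. For both see
\cite{MZ}. Finally it is virtually RFRS in the sense of \cite{Ag}.

\begin{theorem}\label{main}
Let $\Gamma$ and $\Lambda$ be virtually special cocompact lattices in the
isometry group of $\mathbb H^n$, $n\ge4$. If
$\widehat\Gamma\cong\widehat\Lambda$, then
$$\Vol(\Gamma\backslash\mathbb H^n)=\Vol(\Lambda\backslash\mathbb H^n).$$
\end{theorem}

The invariants which are proportional to the volume, such as the simplicial
volume and the $L^2$-torsion, therefore agree as well.

We identify both completions with one group $\Pi$. Intersecting $\Gamma$ and
$\Lambda$ with an open subgroup of $\Pi$ multiplies both volumes by the same
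number. So we assume that $M=\Gamma\backslash\mathbb H^n$ and
$N=\Lambda\backslash\mathbb H^n$ are oriented manifolds. By goodness they
have the same Euler characteristic, which settles the case of even $n$. From
now on
$$n=2r-1,\qquad r\ge3.$$
Let $G$ be the split group $SO_{2r}$ over $\Q$. We regard $SO(n,1)$ as a
subgroup of $G(\C)$ and $\Qb$ as a subfield of $\C$. The holonomy $\rho$ of
$M$ is Zariski dense in $G$ and satisfies $H^1(\Gamma;\mathrm{Ad}\,\rho)=0$.
A homomorphism with this vanishing property has an open orbit in the
representation variety \cite{We}. After conjugation in $G(\C)$ we may thus
assume $\rho(\Gamma)\subset G(\Qb)$.

\begin{lemma}\label{partner}
(a) If $E$ is a continuous finite dimensional representation of $\Pi$ over a
finite extension of $\Q_p$, then $\dim H^i(\Gamma;E)=\dim H^i(\Lambda;E)$
for all $i$.

(b) There are finitely many Zariski dense homomorphisms
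$\rho':\Lambda\to G(\Qb)$ with the following property. For almost every $p$
and every embedding $\iota:\Qb\to\Qb_p$, the homomorphism $\iota\rho$ extends
continuously to $\Pi$, and its restriction to $\Lambda$ is conjugate in
$G(\Qb_p)$ to $\iota\rho'$ for one of these $\rho'$.
\end{lemma}

We call this $\rho'$ a \emph{partner} of $\rho$ at $\iota$.

\begin{proof}
(a) Choose an invariant lattice $E_0$. Both groups have finite classifying
spaces, so their cohomology with coefficients in $E_0$ is the inverse limit
of that with coefficients in $E_0/p^m$. Now use goodness.

(b) For almost all $p$ the group $\iota\rho(\Gamma)$ consists of integral
matrices over a finite extension of $\Q_p$, so $\iota\rho$ extends. The
restriction to $\Lambda$ has the same Zariski closure, and by (a) its adjoint
representation has no first cohomology. Hence its orbit in $\Hom(\Lambda,G)$
is open. There are finitely many open orbits, and each contains a
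$\Qb$-point.
\end{proof}

The next lemma is a form of the argument used for the support problem in
\cite{CS} and \cite{BGK}. Let $\OO$ be a ring of $S$-integers in a number
field containing $\sqrt{-1}$, and let $s\ge1$. The group $K_{2s-1}(\OO)$ is
finitely generated; for $s=1$ it is the group of units. For every prime $l$
the natural \'etale Chern class
$$K_{2s-1}(\OO)\otimes\Z_l\longrightarrow H^1(\OO[1/l],\Z_l(s))$$
has finite kernel. This is Kummer theory for $s=1$ and Soul\'e's theorem for
$s>1$ \cite{So,DF}.

\begin{lemma}\label{detect}
Let $\beta_1,\dots,\beta_u\in K_{2s-1}(\OO)\otimes\widehat\Z$ have infinite
order. Then there are infinitely many primes $\pp$ such that every $\beta_j$
has nonzero image in the finite group $K_{2s-1}(\OO/\pp)$.
\end{lemma}

\begin{proof}
Choose primes $l_j$ such that the $l_j$-component of $\beta_j$ has infinite
order, and put $m=\prod l_j$. The Chern class of this component has infinite
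order. Represent it by a continuous cocycle $c_j$ on
$\mathcal G=\pi_1(\mathrm{Spec}\,\OO[1/m])$. Let $\omega_j$ be the $s$-th
power of the $l_j$-adic cyclotomic character, and
$\mathcal G_0=\bigcap\ker\omega_j$.

The restriction of $c_j$ to $\mathcal G_0$ is a homomorphism to $\Z_{l_j}$.
It is not zero. Otherwise $c_j$ would come from the abelian group
$\mathcal G/\mathcal G_0$, and its class would be killed by all the numbers
$\omega_j(g)-1$. So its kernel has measure zero in $\mathcal G_0$, and there
is $g\in\mathcal G_0$ with $c_j(g)\ne0$ for all $j$. Every $g'$ close to $g$
satisfies
$$c_j(g')\notin(\omega_j(g')-1)\Z_{l_j}\quad\text{for all }j.$$
By Chebotarev's theorem infinitely many $\pp$ have such a Frobenius element.
For these $\pp$ every $c_j$ is nonzero in $H^1(\OO/\pp,\Z_{l_j}(s))$.
\end{proof}

Let $H$ be $H_1(\Gamma;\Z)$ modulo torsion, and $X=\Hom(H,\C^*)$. For
$k\ge1$ let $V_k$ be the representation of $G$ with highest weight
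$$(\lambda_1,\dots,\lambda_r)=(2k-1,\dots,2k-1,k).$$
Let $E_k$ be the sum of $V_k$ and the representation in which $\lambda_r$ is
replaced by $-\lambda_r$. On $SO_0(n,1)$ the second summand is the conjugate
dual of $V_k$. We regard $E_k$ as a representation of $\Gamma$ through
$\rho$.

For $1\ne\gamma\in\Gamma$ write $\ell(\gamma)$ for the translation length,
$\theta_\gamma\in SO(n-1)$ for the rotational part, and $m(\gamma)$ for the
index of $\langle\gamma\rangle$ in its centralizer. Put
$D(\gamma)=e^{(r-1)\ell(\gamma)}\det(1-e^{-\ell(\gamma)}\theta_\gamma)$.
These numbers are positive and bounded away from zero. Define
$$w_k(\gamma)=\frac1{m(\gamma)D(\gamma)}\sum_{j=1}^r(-1)^{r-j}\,
e^{-(\lambda_j+r-j)\ell(\gamma)}\,\xi_{k,j}(\theta_\gamma).$$
Here $\xi_{k,j}$ is the sum of two irreducible characters of $SO(n-1)$. One
has highest weight
$(\lambda_1+1,\dots,\lambda_{j-1}+1,\lambda_{j+1},\dots,\lambda_r)$, and in
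the other the sign of the last entry is reversed. Note that $|\xi_{k,j}|$ is
bounded by a polynomial in $k$.

For an acyclic representation $E$ let $\tau(E)\in\C^*$ be the Reidemeister
torsion of $C^*(M;E)$, taken with respect to fixed lifts of the cells. The
following is a twisted version of a formula of M\"uller and Pfaff \cite{MP}.

\begin{lemma}\label{torsion}
Let $\sigma$ be a finite dimensional unitary representation of $\Gamma$ and
let $\Omega\subset X$ be compact. For large $k$ and all $\chi\in\Omega$ the
representation $E_k\otimes\sigma\otimes\chi$ is acyclic and, with the
appropriate one of the two conventions $\tau^{\pm1}$,
$$\tau(E_k\otimes\sigma\otimes\chi)=c_k\,\chi(h_k)\,
\exp\sum_{[\gamma]\ne1}w_k(\gamma)\tr\sigma(\gamma)\,\chi(\gamma),$$
where $c_k\in\C^*$ and $h_k\in H$ do not depend on $\chi$. The sum over the
conjugacy classes converges absolutely and tends to $0$ as $k\to\infty$,
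uniformly on $\Omega$.
\end{lemma}

\begin{proof}
The last statement holds because $|\chi(\gamma)|$ and the number of classes
grow at most exponentially with the length.

Let $\chi$ be unitary. We estimate the Hodge Laplacian as in \cite{BV}. By
Kuga's formula its eigenvalues have the form
$$\sum_{i\le r}(\lambda_i+r-i)^2-\nu^2-\sum_{i<r}(|\mu_i|+r-1-i)^2 .$$
Here $(\mu,\nu)$ is the parameter of a principal series with a unitary
subquotient, so $\nu^2\le(r-1)^2$. The $SO(n-1)$-type $\mu$ occurs in
$\wedge^*\R^n\otimes E_k$, so $|\mu_i|\le\lambda_i+1$. All eigenvalues are
therefore at least $k^2-(r-1)^2$. Passing to a non-unitary $\chi$ adds to the
differential the product with a closed $1$-form, which can be chosen bounded
uniformly for $\chi\in\Omega$. This proves acyclicity for large $k$.

Put $a_j=\lambda_j+r-j$. The combination $\sum_q(-1)^qq\,\tr e^{-t\Delta_q}$
of the heat kernels of $\mathbb H^n$ with coefficients in $V_k$ is a function
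on $SO_0(n,1)$. By \cite{MP} its trace in the unitary principal series
$(\mu,iy)$ is $(-1)^je^{-t(y^2+a_j^2)}$ if $\mu$ is a constituent of
$\xi_{k,j}$, and zero for all other $\mu$. In the Selberg trace formula with
the unitary twist $\sigma\otimes\chi$, the class $[\gamma]$ thus contributes
$$\frac{\tr\sigma(\gamma)\chi(\gamma)}{m(\gamma)D(\gamma)}
\sum_j(-1)^j\xi_{k,j}(\theta_\gamma)\,
\frac{\ell(\gamma)}{\sqrt{4\pi t}}\,e^{-\ell(\gamma)^2/4t-ta_j^2}.$$
The identity contributes a term independent of $\chi$. One has
$$\int_0^\infty\frac{\ell}{\sqrt{4\pi t}}\,e^{-\ell^2/4t-ta^2}\,\frac{dt}t
=e^{-a\ell}.$$
Analytic and Reidemeister torsion agree for unimodular coefficients
\cite{Mu}. So $|\tau(V_k\otimes\sigma\otimes\chi)|^2$ is a constant times the
exponential in the lemma. By duality \cite{Mi1} it equals
$\tau(E_k\otimes\sigma\otimes\chi)$ up to a constant and a monomial in
$\chi$. This proves the formula for unitary $\chi$. For large $k$ both sides
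are holomorphic on a connected open set containing $\Omega$ and the unitary
characters, so they agree there.
\end{proof}

These torsions see individual closed geodesics, as they do in dimension $3$
\cite{MFP}. We need this in the following form.

\begin{lemma}\label{nonzero}
Let $a\ne0$ be a class function on $\Gamma\setminus\{1\}$ which grows at most
exponentially with the length. Assume that $a$ has the same value on all
shortest classes of its support. Then
$\sum_{[\gamma]}a(\gamma)w_k(\gamma)\ne0$ for infinitely many $k$.
\end{lemma}

\begin{proof}
Let $\gamma_1,\dots,\gamma_u$ represent the shortest classes, with length
$\ell_0$ and value $a_0$. In the alternating sum $w_k$ the last term has
exponent $k$, and all other terms have exponent at least $2k$. Hence
$$e^{k\ell_0}\sum_{[\gamma]}a(\gamma)w_k(\gamma)=a_0\,v(k)+o(1),\qquad
v(k)=\sum_{i=1}^u\frac{\xi_{k,r}(\theta_{\gamma_i})}{m(\gamma_i)D(\gamma_i)}.$$
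The highest weights in $\xi_{k,r}$ are $(2k,\dots,2k,\pm2k)$. By Weyl's
character formula, in its limit form at singular elements, $v(k)$ is a finite
sum of terms $P(k)z^k$ with polynomials $P$ and $|z|=1$. This expression is
also valid at $k=0$, where $\xi_{0,r}=2$ and so $v(0)>0$. A nonzero sequence
of this kind does not tend to $0$.
\end{proof}

The sets
$$J_k=\{\chi\in X\mid H^*(\Gamma;E_k\otimes\chi)\ne0\}$$
are Zariski closed and defined over every number field over which $\rho$ is
defined. Call a subvariety of $X$ \emph{distinguished} if it is an
irreducible component of a finite intersection of sets $\epsilon^{-1}J_k$,
with characters $\epsilon$ of finite order. The empty intersection $X$ is
allowed.

\begin{lemma}\label{points}
For every $0\ne h\in H$ there is a distinguished point $\chi$ such that
$\chi(h)$ is not a root of unity.
\end{lemma}

\begin{proof}
Regard the elements of $H$ as functions on $X$. Among the distinguished
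subvarieties on which $h$ is not a constant root of unity, let $Y$ have least
dimension. Let $Z$ be the intersection of which $Y$ is a component, and
suppose $\dim Y>0$. Choose an irreducible closed curve $C\subset Y$ over
$\Qb$ which lies in no other component of $Z$ and on which $h$ is not a
constant root of unity.

Choose $h_0\in H$ and a tangent vector $\partial$ at a smooth point
$\chi_0\in C$ with $\partial h_0\ne0$. Let $\ell_0$ be the least length of an
element of $\Gamma$ with homology class $h_0$. Fix $d$ so large that an
element of length at most $\ell_0$ whose class is congruent to $h_0$ modulo
$dH$ has class $h_0$. Below, $\epsilon$ runs through the characters of
$H/dH$. Let $L$ be a number field over which $\rho$, $C$ and all $\epsilon$
are defined.

There is a compact set $\Omega\subset X$ which contains
\begin{itemize}
\item a neighbourhood of $\chi_0$,
\item the finitely many points of $C$ on other components of $Z$,
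\item an $L$-conjugate of each point of $C$ at which $h$ is a root of unity.
\end{itemize}
The last condition is empty if $h$ is constant on $C$. Otherwise take a
closed arc of the unit circle which avoids the values of $h$ at the punctures
of $C$. Its preimage in $C$ is compact, and all but finitely many roots of
unity have an $L$-conjugate in the arc.

By Lemma \ref{torsion}, for large $k$ the sets $C\cap\epsilon^{-1}J_k$ miss
$\Omega$. In particular they are finite. Suppose that they are all empty for
all large $k$. Put $F_k(\chi)=\tau(E_k\otimes\chi)/c_k\chi(h_k)$. Then
$\chi\mapsto F_k(\epsilon\chi)$ is a unit on $C$, and its logarithmic
derivative tends to $0$ uniformly near $\chi_0$. The logarithmic derivatives
of units form a discrete subgroup of a finite dimensional space of forms,
because they are determined by their residues at the punctures, which are
integers. So $F_k(\epsilon\chi)$ is constant on $C$ for large $k$. Apply
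$\partial$ to its logarithm, multiply by $\epsilon(h_0)^{-1}$ and sum over
$\epsilon$. If $h_\gamma$ denotes the homology class of $\gamma$, the result
is
$$\sum_{[\gamma]:\ h_\gamma\equiv h_0\bmod dH}
w_k(\gamma)\,\partial h_\gamma=0\qquad\text{for all large }k.$$
This contradicts Lemma \ref{nonzero}.

So there is a point $P\in C\cap\epsilon^{-1}J_k$ for some $\epsilon$ and some
large $k$. Its $L$-conjugates lie in the same set, hence outside $\Omega$.
Therefore $h(P)$ is not a root of unity, and $Y$ is the only component of $Z$
through $P$. A component of $Z\cap\epsilon^{-1}J_k$ through $P$ is then
contained in $Y$ and misses $\chi_0$. This contradicts the choice of $Y$.
\end{proof}

Let $H'$ be $H_1(\Lambda;\Z)$ modulo torsion. Both $H$ and $H'$ are dense
subgroups of the same quotient $\widehat H$ of $\Pi$.

\begin{proposition}\label{regular}
One has $H=H'$.
\end{proposition}

\begin{proof}
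Let $0\ne h\in H$ and take $\chi$ from Lemma \ref{points}. It is an isolated
point of a set $\bigcap\epsilon_i^{-1}J_{k_i}$, so it is algebraic. The
$\epsilon_i$ extend to $\widehat H$ and restrict to $H'$. For each partner
$\rho'$ form the analogous intersection in $\Hom(H',\C^*)$, using the
representations $E_{k_i}\circ\rho'$ of $\Lambda$. Let $\mathcal F$ be the
finite set of all isolated points of these intersections. They are algebraic.

Let $\iota:\Qb\to\Qb_p$ with $p$ large. Characters of $H$ with values in the
units of $\Qb_p$ extend to $\widehat H$. Restriction to $H'$ identifies them
homeomorphically with the unit valued characters of $H'$. By Lemma
\ref{partner} this identification matches the intersection for $\rho$ with
the intersection for its partner at $\iota$. A point of a variety over
$\Qb_p$ is isolated in the $p$-adic topology if and only if it is isolated in
the Zariski topology. So $\iota\chi=\iota\chi'$ on $\widehat H$ for some
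$\chi'\in\mathcal F$, which may depend on $\iota$.

Choose $\OO$ such that $\chi$ and all $\chi'\in\mathcal F$ have values in
$\OO^*$. They extend to maps $\widehat H\to\OO^*\otimes\widehat\Z$. If every
quotient $\chi/\chi'$ had a value of infinite order, Lemma \ref{detect} with
$s=1$ would give infinitely many primes modulo which $\chi$ differs from all
$\chi'$. Hence $\chi=\chi'$ modulo torsion for one $\chi'$. Compose with a
homomorphism $\OO^*\to\Z$ which does not kill $\chi(h)$. We obtain a
continuous homomorphism $\widehat H\to\widehat\Z$ which is integer valued on
both $H$ and $H'$ and does not vanish at $h$.

Since $h$ was arbitrary, such homomorphisms combine to an injection
$\widehat H\to\widehat\Z^b$, where $b$ is the rank of $H$, which maps $H$ and
$H'$ to subgroups of finite index in $\Z^b$. So $H$ and $H'$ are
commensurable. As $\widehat H/H$ and $\widehat H/H'$ are torsion free, they
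are equal.
\end{proof}

\begin{corollary}\label{fibre}
After passing to an open subgroup of $\Pi$, there is a continuous
homomorphism $\phi:\Pi\to\widehat\Z$ which maps both $\Gamma$ and $\Lambda$
onto $\Z$, with kernels of type $FP$ over $\Q$.
\end{corollary}

\begin{proof}
Let $\Sigma(\Gamma)\subset H^1(\Gamma;\R)$ be the set of nonzero classes
$\phi$ such that the rational Novikov homology vanishes for $\phi$ and
$-\phi$. It is an open cone, and membership passes to subgroups of finite
index. Its integral classes have kernels of type $FP$ over $\Q$ \cite{Fi}.
Our groups are $L^2$-acyclic because $n$ is odd, and we may assume that they
are RFRS. Kielak's theorem \cite[Theorem 5.2]{Ki} then gives a subgroup
$\Gamma_1$ of finite index such that the closure of $\Sigma(\Gamma_1)$
contains $H^1(\Gamma;\R)$.

Apply the same theorem to the corresponding subgroup $\Lambda_1$. This gives
$\Lambda_2\subset\Lambda_1$, with corresponding subgroup $\Gamma_2$.
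Proposition \ref{regular} identifies $H^1(\Gamma_i;\Z)$ with
$H^1(\Lambda_i;\Z)$, compatibly with restriction. A class of
$\Sigma(\Gamma_1)$ lies in $\Sigma(\Gamma_2)$ and in the closure of
$\Sigma(\Lambda_2)$. So the open cone
$\Sigma(\Gamma_2)\cap\Sigma(\Lambda_2)$ is not empty, and it contains a
primitive integral class.
\end{proof}

We pass to this subgroup and keep the notation. Let $K=\Lambda\cap\ker\phi$
and choose $t\in\Lambda$ with $\phi(t)=1$. Take a finite projective
resolution of $\Q$ over $\Q K$ and a chain map which realizes conjugation by
$t$. Write the modules as summands of free ones, extend the map by zero and
multiply by $t$. This gives a square matrix
$$A=\sum_{s\in S}A(s)\,s,\qquad S\subset\Lambda\cap\phi^{-1}(1)\text{ finite},$$
where the $A(s)$ are grading preserving endomorphisms of a graded
$\Q$-vector space. Write $\str$ for the alternating trace. For a conjugacy
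class $c\subset\Lambda$ with $\phi(c)=j>0$, let $f(c)$ be the sum of the
coefficients of the elements of $c$ in $\str A^j\in\Q\Lambda$. The Hopf trace
formula gives
\begin{equation}\label{lef}
\str\bigl(t^j\mid H^*(K;E)\bigr)=\sum_{\phi(c)=j}f(c)\tr E(c)
\end{equation}
for every finite dimensional complex representation $E$ of $\Lambda$. Let
$\mathcal S\subset\Lambda$ be the union of the classes with $f(c)\ne0$.

\begin{lemma}\label{classes}
(a) Every element of $\mathcal S$ is conjugate in $\Pi$ to an element of
$\Gamma$.

(b) $\mathcal S$ is dense in $\Pi$.
\end{lemma}

\begin{proof}
(a) Let $\sigma$ be a representation of a finite quotient of $\Pi$ over
$\Qb$, and let $B$ be a Jordan block with eigenvalue $\alpha\in\Qb^*$. At a
prime where $\alpha$ is a unit, $\sigma\otimes B^\phi$ is a continuous
representation of $\Pi$. By the Wang sequence
$$\dim H^i(\Lambda;\sigma\otimes B^\phi)=d_i+d_{i-1},$$
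where, for a large enough block, $d_i$ is the multiplicity of the eigenvalue
$\alpha^{-1}$ of $t$ on $H^i(K;\sigma)$. The same holds for $\Gamma$. By
Lemma \ref{partner}(a) the multiplicities agree for the two groups. Hence so
do the numbers (\ref{lef}) for $E=\sigma$ and their analogues for $\Gamma$.

Finitely many conjugacy classes of $\Pi$ are separated in a finite quotient.
So for each $j$ the finite formal sum $\sum_{\phi(c)=j}f(c)\,c$ and its
analogue for $\Gamma$ agree as sums of conjugacy classes of $\Pi$. By
conjugacy separability different classes of $\Lambda$ remain different in
$\Pi$, and (a) follows.

(b) Suppose that the image of $\mathcal S$ misses a conjugacy class $C$ of a
finite quotient of $\Pi$. Write the indicator function of $C$ as
$\sum_\sigma a_\sigma\tr\sigma$. We use Lemmas \ref{torsion} and
\ref{nonzero} for $N$ and its own holonomy. Up to a constant, a power of $z$
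and inversion, $\tau(E\otimes z^\phi)$ equals
$\prod_i\det(1-zt\mid H^i(K;E))^{(-1)^i}$ \cite{Mi2}. By (\ref{lef}) the
rational function
$$\sum_\sigma a_\sigma\,z\frac d{dz}\log\tau(E_k\otimes\sigma\otimes z^\phi)$$
has constant Taylor series at $0$, so it is constant. Expand it on the unit
circle by Lemma \ref{torsion}. For all $j\ne0$ and all large $k$ we find that
the sum of $w_k(\gamma)$ over the classes with image in $C$ and
$\phi(\gamma)=j$ is zero. Such classes exist for some $j\ne0$. This
contradicts Lemma \ref{nonzero}.
\end{proof}

Density in $\Pi$ gives no information at the real place. For that we need a
multiplicative structure on $\mathcal S$. If $w=s_1\cdots s_j$ is a nonempty
word in the alphabet $S$, write $\bar w$ for its value in $\Lambda$. Every
class in $\mathcal S$ contains such a value.

\begin{lemma}\label{transfer}
There is a homomorphism $T$ from the semigroup of words to the grading
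preserving endomorphisms of a finite dimensional graded $\Q$-vector space
such that
$$\bar w\in\mathcal S\iff\str T(w)\ne0 .$$
\end{lemma}

\begin{proof}
Paths in $\Lambda$ with steps in $S$ are uniform quasi-geodesics, since
$\phi$ increases by $1$ at each step. Let $w$ and $w'$ be words of length $j$
with $\bar w'=h^{-1}\bar wh$ and $h\in K$. Let $(p_i)_{i\in\Z}$ be the path
with $p_0=1$ which reads $w$ periodically, and $(p_i')$ the path with
$p_0'=h$ which reads $w'$ periodically. Both are invariant under $\bar w$. By
the Morse lemma their Hausdorff distance is bounded by a constant independent
of $w$, $w'$ and $h$. Since $\phi(p_i)=i=\phi(p_i')$, all elements
$p_i^{-1}p_i'$ lie in a fixed finite set $F\subset K$.

Put $A(g)=0$ for $g\notin S$ and define the block matrices
$$T(s)=\bigl(A(h^{-1}sh')\bigr)_{h,h'\in F}.$$
Let $u(g)$ be the coefficient of $g$ in $\str A^j$. Multiplying out, the
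choice of $F$ gives
$$\str T(w)=\sum_{h\in K}u(h^{-1}\bar wh).$$
The union of $p_0K,\dots,p_{j-1}K$ is a set of representatives for
$\langle\bar w\rangle\backslash\Lambda$, and $p_i^{-1}\bar wp_i$ is the value
of a cyclic rotation of $w$. Rotation does not change $\str T(w)$. Summing
over the rotations we get
$$j\,\str T(w)=m(\bar w)\,f([\bar w]).\qedhere$$
\end{proof}

The first half of the next proof is a simple case of the structure theory of
linear semigroups \cite{Ok}.

\begin{lemma}\label{semigroup}
Let $\rho'$ be a partner. There are a semigroup $\mathcal P$ of words and a
homomorphism $R$ from $\mathcal P$ to the grading preserving automorphisms of
a finite dimensional graded vector space such that
\begin{itemize}
\item $\str T=\str R$ on $\mathcal P$, and this function is not zero;
\item the elements $\rho'(\bar v)$, $v\in\mathcal P$, are Zariski dense in
$G$.
\end{itemize}
\end{lemma}

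\begin{proof}
Let $d$ be the size of the matrices $T(s)$, and let $\mathcal W$ be the set
of words with $\str T(w)\ne0$. For $w\in\mathcal W$ let $e=e(w)\ge1$ be the
rank of $T(w^d)$. The image $I_w$ and the kernel of $T(w^d)$ are
complementary graded subspaces. So $X_w=\wedge^eT(w^d)$ has rank one and
nonzero trace. The words $v$ with $\wedge^eT(v)\in\Q^*X_w$ form a semigroup
$\mathcal P_w$. For these words $T(v)$ has the same image and kernel as
$T(w^d)$. Thus $R(v)=T(v)|I_w$ is invertible and $\str R(v)=\str T(v)$.
Moreover $w^j\in\mathcal P_w$ for $j\ge d$. The number $\str T(w^j)$ is a
signed sum of $j$-th powers of nonzero eigenvalues. It is nonzero for $j=1$,
hence for infinitely many $j$. So each $\mathcal P_w$ has the first property.

Let $\Lambda_w$ be the group generated by the values of $\mathcal P_w$.
Choose finitely many $w_i\in\mathcal W$ such that, for each $e$, the
$X_{w_i}$ with $e(w_i)=e$ have the same span as all $X_w$ with $e(w)=e$. Let
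$w\in\mathcal W$. Since $\tr X_w^2\ne0$, there is $i$ with $e(w_i)=e(w)$ and
$\tr(X_{w_i}X_w)\ne0$. Then $X_{w_i}X_wX_{w_i}\in\Q^*X_{w_i}$. So the words
$$w_i^d,\qquad w_i^d\,w^d\,w_i^d,\qquad w_i^d\,w^{d+1}\,w_i^d$$
lie in $\mathcal P_{w_i}$, and $\bar w\in\Lambda_{w_i}$. Hence $\mathcal S$
is covered by the conjugates of the finitely many groups $\Lambda_{w_i}$.

The Zariski closure of a subsemigroup of $G$ is a group. It remains to show
that some $\rho'(\Lambda_{w_i})$ is Zariski dense. Suppose not. Let $\rho'$
be defined over the number field $L$, and let $\Lambda_0$ be the normal
subgroup of finite index on which its spinor norm is trivial. Then
$\mathcal S\cap\Lambda_0$ is covered by the $\Lambda_0$-conjugates of
finitely many subgroups $\Delta_1,\dots,\Delta_u$ of $\Lambda_0$ whose images
are not Zariski dense.

Reduce modulo a prime of $L$ with residue field $\F_p$, $p$ large. By strong
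approximation \cite{Wf,No}, $\Lambda_0$ maps onto the simple group
$Q_p=P\Omega^+_{2r}(\F_p)$. The image of $\Delta_i$ has $O(p^{\dim G-1})$
elements, so it is a proper subgroup. A finite group is not a union of
conjugates of a proper subgroup, so this image misses a conjugacy class of
$Q_p$. Take different such primes $p_1,\dots,p_u$. The $Q_{p_i}$ are
non-isomorphic simple groups, so $\Lambda_0$ maps onto their product. An
element whose $i$-th coordinate lies in a class missed by $\Delta_i$, for
every $i$, is not in the image of $\mathcal S\cap\Lambda_0$. This contradicts
Lemma \ref{classes}(b).
\end{proof}

\begin{lemma}\label{real}
All partners have the same character in every algebraic representation of
$G$. Each partner is conjugate in $G(\C)$ to a homomorphism into $SO(n,1)$.
\end{lemma}

\begin{proof}
Two representations of $\Lambda$ over $\Qb$ whose characters agree on
$\mathcal S$ have the same character. Indeed, at a large prime both extend
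continuously to $\Pi$, where $\mathcal S$ is dense.

Let $g\in\mathcal S$ be conjugate in $\Pi$ to $\gamma\in\Gamma$. For every
partner $\rho'$ and every representation $W$ of $G$ we have
\begin{equation}\label{traces}
\tr W(\rho'(g))=\tr W(\rho(\gamma)),
\end{equation}
because this holds after applying some $\iota$. The first statement follows.
It also follows that
\begin{itemize}
\item[$(*)$] for $g\in\mathcal S$ the matrix $\rho'(g)$ has two simple
eigenvalues $e^{\pm\ell}$ with $\ell>0$, and its other eigenvalues have
modulus $1$.
\end{itemize}
By (\ref{traces}) the character of $\rho'$ on $\C^{2r}$ is real on
$\mathcal S$. Comparing $\rho'$ with its complex conjugate, we see that it is
real on $\Lambda$. This representation is irreducible, and it is not
quaternionic because of the simple real eigenvalue in $(*)$. So it is defined
over $\R$, and $\rho'$ is conjugate into $SO(p,q)$ for some $p\ge q\ge1$ with
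$p+q=2r$.

Suppose $q\ge2$. Take $\mathcal P$ and $R$ from Lemma \ref{semigroup}. A
Zariski dense subsemigroup of a real semisimple group contains an element
whose Jordan projection lies in the open Weyl chamber \cite{Pr,BQ}. Since
$r\ge3$, there is therefore $a\in\mathcal P$ such that the three largest
moduli of eigenvalues of $\rho'(\bar a)$, counted with multiplicity, satisfy
$$\alpha_1>\alpha_2>\alpha_3\ge1 .$$
Let $\pi$ be the spectral projection of $\wedge^2\rho'(\bar a)$ for its simple
dominant eigenvalue, which has modulus $\alpha_1\alpha_2$. The function
$g\mapsto\tr(\pi\cdot\wedge^2g)$ on $G$ has the value $1$ at the identity.

The Zariski closure of $\{(R(v),\rho'(\bar v))\mid v\in\mathcal P\}$ is an
algebraic group, and each of its components maps onto $G$. On some component
$\str R$ does not vanish identically, and $\tr(\pi\cdot\wedge^2g)$ vanishes
identically on none. So there is $b\in\mathcal P$ with
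$$\str R(b)\ne0\quad\text{and}\quad
\tr\bigl(\pi\cdot\wedge^2\rho'(\bar b)\bigr)\ne0 .$$
As $R(a)$ is invertible, $\str R(a^jb)\ne0$ for infinitely many $j>0$. For
these $j$ the matrix $g_j=\rho'(\bar a^j\bar b)$ satisfies $(*)$, by Lemma
\ref{transfer}. Hence
$$|\tr\wedge^2g_j|=O(\|g_j\|)=O(\alpha_1^j).$$
But by the choice of $b$ the left side is asymptotic to a positive multiple
of $(\alpha_1\alpha_2)^j$. This contradiction shows $q=1$.
\end{proof}

The volume $\Vol(\rho')$ of a homomorphism $\rho':\Lambda\to SO(n,1)$ is the
value on $[N]$ of the pulled back volume class of $\mathbb H^n$. One has
\begin{equation}\label{mw}
|\Vol(\rho')|\le\Vol(N),
\end{equation}
with equality only if the action of $\Lambda$ through $\rho'$ is conjugate to
the given one by an isometry \cite{BCG}. We express volumes by algebraic
$K$-theory, as Goncharov did in \cite{Go}.

\begin{lemma}\label{volume}
Every partner $\rho'$ satisfies $|\Vol(\rho')|=\Vol(M)$.
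\end{lemma}

\begin{proof}
There is a homomorphism
$$\kappa:H_n(GL(\mathcal R);\Z)\longrightarrow K_n(\mathcal R),$$
natural in the ring $\mathcal R$, which is rationally a fixed nonzero
multiple of the projection onto the primitive part. To construct it, note
that the positive stable stems are finite, so that there is a map of spectra
$H\Z\to\tau_{\le n}\mathbb S$ of nonzero degree on $\pi_0$. Smash it with the
connective $K$-theory spectrum of $\mathcal R$, and compose with the map from
the homology of $GL(\mathcal R)$ to the homology of this spectrum. The Borel
class $b_n\in H^n_c(GL(\C);\R)$ is primitive \cite{Bo}, so it factors through
$\kappa$.

Let $U=\wedge^r_+\C^{2r}$, an irreducible representation of $G$. Then
$U^*b_n$ restricts on $SO(n,1)$ to a nonzero multiple of the volume class. To
see this, pass to compact duals. There $b_n$ is the primitive generator of
the cohomology of the unitary group, and it is pulled back to
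$S^n=SO(2r)/SO(2r-1)$ by $g\mapsto U(g)U(\vartheta g)^{-1}$, where
$\vartheta$ is conjugation by a reflection. The further pullback to $SO(2r)$
is, up to a nonzero factor, the suspension of
$$\mathrm{ch}_r(\wedge^r_+)-\mathrm{ch}_r(\wedge^r_-)=2^rx_1\cdots x_r ,$$
where $\pm x_i$ are the weights of $\C^{2r}$. This is $2^r$ times the Euler
class, whose suspension is not zero.

Choose $\OO$ such that $U\rho$ and $U\rho'$ have entries in $\OO$, and put
$$x=\kappa\bigl((U\rho)_*[M]\bigr),\qquad
x'=\kappa\bigl((U\rho')_*[N]\bigr)\qquad\text{in }K_n(\OO).$$
The Borel regulators of $x$ and $x'$ are $\pm c\Vol(M)$ and
$\pm c\Vol(\rho')$, with the same constant $c\ne0$. In particular $x$ has
infinite order.

By goodness, $[M]$ and $[N]$ are both topological generators of
$H_n(\Pi;\widehat\Z)\cong\widehat\Z$. So $[M]=\mu[N]$ with
$\mu\in\widehat\Z^*$. By Lemmas \ref{partner} and \ref{real}, for almost
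every prime $\pp$ the $\pp$-adic extensions of $U\rho$ and $U\rho'$ to $\Pi$
have the same character. For almost every $\pp$ their reductions are
absolutely irreducible, and hence conjugate over $\OO/\pp$. By naturality of
$\kappa$, the element $x-\mu x'$ then has zero image in $K_n(\OO/\pp)$.

Lemma \ref{detect} with $s=r$ shows that $x-\mu x'$ has finite order. Modulo
torsion, $x$ and $x'$ lie in a finitely generated free abelian group, and
$x\ne0$. So $x=\mu x'$ forces $\mu$ to be a rational number. It is a unit at
every prime, hence $\mu=\pm1$. Taking regulators proves the lemma.

Together with (\ref{mw}) this gives $\Vol(M)\le\Vol(N)$. The hypotheses and
Corollary \ref{fibre} are symmetric in $\Gamma$ and $\Lambda$, so Theorem
\ref{main} is proved.
\end{proof}

\begin{proposition}
Let $n\ge5$ be odd in Theorem \ref{main}. After passing to corresponding
subgroups of finite index, every partner of the holonomy of $\Gamma$ induces
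the given action of $\Lambda$ on $\mathbb H^n$, up to an isometry. The
adjoint trace fields of $\Gamma$ and $\Lambda$ are the same subfield of $\R$.
\end{proposition}

\begin{proof}
By Theorem \ref{main} and Lemma \ref{volume} equality holds in (\ref{mw}).
This is the first statement. The adjoint trace field does not change on
passing to a subgroup of finite index \cite{Vi}. Consider an automorphism of
$\Qb$ which fixes the trace field of $\Gamma$ pointwise. By (\ref{traces}) it
fixes $\tr\mathrm{Ad}\,\rho'$ on $\mathcal S$, hence on $\Lambda$, as in the
proof of Lemma \ref{real}. So the trace field of $\Lambda$ is contained in
that of $\Gamma$. The other inclusion follows by symmetry.
\end{proof}

\end{document}
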